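# An Iwasawa formula for Ш of every elliptic curve over ℚ at every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an exact asymptotic formula for the $p$-part of the Tate–Shafarevich group of an elliptic curve over $\mathbb Q$ in the cyclotomic $\mathbb Z_p$-extension, with no hypothesis on the curve or on $p$. At additive potentially supersingular primes, the only general result was the formula of T. and V. Dokchitser for the ratio between two isogenous curves, which holds up to a bounded error. We also show that their error term depends only on the parity of the layer.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve, $p$ a prime, and $\mathbb Q_n$ the $n$th layer of the cyclotomic $\mathbb Z_p$-extension. Write $Ш^\circ$ for $Ш$ modulo its divisible part, and put
$$e_n=e_n(E)=\operatorname{ord}_p|Ш^\circ(E/\mathbb Q_n)[p^\infty]|.$$
This is finite unconditionally.

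### Previous results

For isogenous curves $E,E'$, T. and V. Dokchitser [DD, Thm 1.1] proved
$$e_n(E)-e_n(E')=\mu p^n+\nu+\epsilon(n),\qquad |\epsilon(n)|\le 17/2,\tag{1}$$
for large $n$, with an explicit $\mu\in\frac1{12}\mathbb Z$. In the $l$-cyclotomic tower with $l\neq p$ their formula has no error term. Fractional values of $\mu$ occur at additive potentially supersingular primes, and they ask what gives rise to such growth.

Formulas for $e_n(E)$ itself were known in the following cases.

- For good ordinary reduction they follow from Mazur [Ma] and Kato [Ka]. See [Gr], [De] and [LPP] for multiplicative and potentially ordinary reduction.
- For good supersingular reduction they are due to Kurihara [Ku], Perrin-Riou [PR], Kobayashi [Ko] and Sprung [Sp]. See [KO] for results at $p=2$.
- For additive potentially supersingular reduction, quadratic twists of curves with good reduction are accessible by twisting. Beyond this, Forrás and Lei [FL] recently treated certain curves with CM by $\mathbb Q(i)$ or $\mathbb Q(\sqrt{-3})$, at inert primes $p\ge5$. They leave open the non-CM and the ramified cases.

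### New results

Throughout, put $r=2$ if $p$ is odd, and $r=12$ if $p=2$.

Suppose $E$ is potentially supersingular at $p$. Let $\mathfrak h\in(0,1]$ be the valuation, truncated at $1$, of the Hasse invariant of a model with good reduction, and put
$$\eta(E)=\frac1{p-1}\min\Big(\mathfrak h,\frac p{p+1}\Big)>0 .$$

**Theorem A.** *Let $E/\mathbb Q$ be any elliptic curve and $p$ any prime.*

1. *There are $\lambda\in\mathbb Q$ and rational numbers $\mu_n,\nu_n$, depending only on $n$ modulo $r$, such that*
$$e_n(E)=\mu_np^n+\lambda n+\nu_n\qquad\text{for all large }n.$$
2. *If $E$ is potentially supersingular at $p$, then $\mu_n\ge\eta(E)$ for all $n$.*
3. *Suppose $p=2$ and $\mathbb Q_2(E[2])/\mathbb Q_2$ is unramified of degree $3$, as for $y^2=x^3+x+1$. Then no formula as in part 1 holds with a period prime to $3$.*

Thus each term on the left of (1) satisfies an exact formula, and no isogeny is needed.

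The bound in part 2 is attained by the curves of [Ku], for which $\mu_n=p/(p^2-1)$. As a new example, take the curve 75A2 and $p=5$. Here $c_4=-2000$ and $\operatorname{ord}_5\Delta=8$, so $\mathfrak h=1/3$ and $e_n\ge 5^n/12-O(n)$. Formula (1) gives no growth for this curve, since it has the smaller $Ш$ in its isogeny class.

Part 3 shows that the usual even/odd pattern of supersingular Iwasawa theory fails at $p=2$.

The next result makes the error terms of [DD, Thms 1.1 and 1.2] exact.

**Theorem B.** *Let $\bigcup F_n$ be a $\mathbb Z_l$-extension of a number field $F$, and let $\iota:E\to E'$ be an isogeny of elliptic curves over $F$. There are $\nu,\nu'\in\mathbb Q$ such that for large $n$*
$$\operatorname{ord}_p\left(\frac{|\mathrm{Sel}^{\rm div}_{p^\infty}(E/F_n)[\iota]|}{|\mathrm{Sel}^{\rm div}_{p^\infty}(E'/F_n)[\iota^t]|}\cdot\frac{|Ш^\circ(E/F_n)[p^\infty]|}{|Ш^\circ(E'/F_n)[p^\infty]|}\right)=\mu l^n+\nu+(-1)^n\nu',$$
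*where $\mu$ is the constant of [DD, Thm 1.2]. In particular, $\epsilon(n)$ in (1) eventually depends only on the parity of $n$.*

For tame reduction this can be read off from [DD]. The new case is wild reduction.

There is also an analytic counterpart of Theorem A. Fix embeddings of $\overline{\mathbb Q}$ into $\mathbb C$ and $\mathbb C_p$, let $\tau(\chi)$ denote the Gauss sum, and put $D_n=p^n-p^{n-1}$.

**Theorem C.** *For any $E/\mathbb Q$ and any $p$, there are $r$-periodic rational sequences $\alpha'_n,\beta'_n$ such that*
$$\operatorname{ord}_p\big(\tau(\bar\chi)L(E,\chi,1)/\Omega_E\big)=\alpha'_n+\beta'_n/D_n$$
*for large $n$ and all characters $\chi$ of $\operatorname{Gal}(\mathbb Q_n/\mathbb Q)$ of order $p^n$.*

*If $E$ is additive at $p$, then the Mazur–Tate elements $\theta_n$ have eventually $r$-periodic $\mu$-invariants, and $\lambda(\theta_n)=a_np^n+b_n$ for large $n$, with $a_n,b_n$ $r$-periodic.*

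This proves the regularity observed numerically in [DL] and [LPP]. We do not determine the precise constants conjectured in [LPP], and we do not know whether the period $12$ is optimal.

### Method

The global argument follows Kurihara, Perrin-Riou and Kobayashi. It reduces $e_n-e_{n-1}$ to the dual exponentials of one Iwasawa cohomology class and to the volume of the group of local points.

The main new step is to compute the valuations of these dual exponentials without Coleman maps or systems of local points. By the reciprocity law of Cherbonnier and Colmez, they are Hodge–Tate periods of a single overconvergent vector, and we show that such periods have periodic asymptotics (§§2–3). Formula (12) below identifies the fractional growth rates as valuations of Hodge–Tate periods.

The volumes are treated in §4 using the congruences behind the field of norms [Wi], in the spirit of Chai's congruences for Néron models [Ch].

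### Conventions

Statements about sequences are meant for all large $n$. A sequence is *$m$-regular* if it equals $\alpha_nD_n+\beta_n$ with $\alpha_n,\beta_n$ rational and $m$-periodic.

Let $v$ be the valuation on $\mathbb C_p$ with $v(p)=1$. Write $\operatorname{len}$ for length over $\mathbb Z_p$. For lattices $A,B$ in a $\mathbb Q_p$-vector space, put
$$[A:B]=\operatorname{len}(A/A\cap B)-\operatorname{len}(B/A\cap B).$$

Let $\Lambda=\mathbb Z_p[[\operatorname{Gal}(\mathbb Q_\infty/\mathbb Q)]]$, and fix a topological generator $\gamma$ of the Galois group. Put
$$\omega_n=\gamma^{p^n}-1,\qquad \Phi_n=\omega_n/\omega_{n-1},\qquad \Lambda_n=\Lambda/\omega_n,\qquad R_n=\Lambda/\Phi_n\cong\mathbb Z_p[\zeta_{p^n}].$$
Finally, put $s=n+1$ for odd $p$ and $s=n+2$ for $p=2$, so that $\mathbb Q_n$ has conductor $p^s$.

## 2. The Hodge–Tate map

Let $T=T_pE$ and $V=T[1/p]$, and let $\rho$ be the action of $G_{\mathbb Q_p}$ on $T$. Fix a nonzero invariant differential $\omega$ on $E$. It identifies $\operatorname{Lie}E$ with $\mathbb Q_p$, and it is a basis of the dual line $\operatorname{Fil}^0D_{\rm dR}(V)$.

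Complete $\omega$ to a basis $\omega,\xi$ of $D_{\rm dR}(V)$. Then
$$B_{\rm dR}^+\otimes V=B_{\rm dR}^+\,\omega\oplus B_{\rm dR}^+\,t\xi .\tag{2}$$
The $\omega$-coordinate modulo $t$ is a Galois-equivariant linear surjection
$$h:\mathbb C_p\otimes V\to\mathbb C_p.$$
Up to sign, $h(\cdot)\omega$ is the Hodge–Tate map of [Ta].

Let $W=W(\overline{\mathbb F}_p)$ and $T_W=W\otimes T$. Let $\sigma$ be the Frobenius of $W$, acting on $T_W$ through the first factor. For $a\in T_W[1/p]$ put
$$N(a)=v(h(a))\in\mathbb Q\cup\{\infty\}.$$

**Lemma 2.1.** $N\circ\sigma^r=N$.

*Proof.* Since $h$ is equivariant, $N$ is invariant under $\rho(g)$ for $g$ in inertia, and under $\rho(g)\sigma$ for $g$ a Frobenius lift. So if $u$ lies in the image of inertia, then
$$N(xa)\ge N(a)\qquad\text{for all }x\in W[u].\tag{3}$$

Suppose that $\mathbb Z_p[u]$ is the maximal order of a quadratic étale algebra. Then $T$ is free of rank one over $\mathbb Z_p[u]$. The ring $W[u]$ is either $W\times W$ or a discrete valuation ring, so $\sigma^2$ fixes each of its ideals. Hence $a$ and $\sigma^2a$ generate the same $W[u]$-module, and (3) gives $N(\sigma^2a)=N(a)$.

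The character $\det\rho$ maps inertia onto $\mathbb Z_p^\times$. For odd $p$, choose $u$ with $\det u$ a non-square modulo $p$. Its eigenvalues are distinct modulo $p$, so the preceding paragraph applies.

For $p=2$, choose $u$ with $\det u=-1$. If $\operatorname{tr}u$ is odd, the eigenvalues are again distinct modulo $2$. If $\operatorname{tr}u=2m$, then $(u-m)^2=m^2+1$. For odd $m$ this equation is Eisenstein, so $\mathbb Z_2[u]$ is maximal.

It remains to treat even $m$. The eigenvalues of $u$ then lie in $W_2=W(\mathbb F_4)$ and differ by twice a unit. Let $t_1,t_2\in W_2\otimes V$ be eigenvectors and $\pi_1,\pi_2$ the corresponding projectors, so that $2\pi_i\in W[u]$. The function $N'=\min_i N\circ\pi_i$ is $\sigma^2$-invariant, and (3) gives $N'\le N\le N'+1$.

We may assume $N\ne N'$. Then $N(\pi_1a)=N(\pi_2a)<\infty$ for some $a$, so we can rescale to have $N(t_1)=N(t_2)=c$. Put $M=W_2t_1\oplus W_2t_2$ and $M_W=WM$. We have $c\le N\le c+1$ on $M_W\smallsetminus2M_W$, and $N\ge c+1$ on $2M_W$.

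It follows that for $a\in M_W\smallsetminus 2M_W$, the value $N(a)$ depends only on the line spanned by $a$ modulo $2$. It exceeds $c$ on exactly one line $\ell$. If $\ell$ is defined over $\mathbb F_4$, then $N\circ\sigma^2=N$.

Otherwise $M=\{a\in W_2\otimes V:N(a)\ge c\}$. Let $b=\rho(g)^2$ for a Frobenius lift $g$. Since $N\circ b\sigma^2=N$, we have $bM=M$. The characteristic polynomial of $b$ has coefficients in $\mathbb Z_2$, so its eigenvalues on $M/2M$ lie in $\mathbb F_4^\times$. Hence $b^6=1$ on $M/2M$. Therefore $N\circ b^6=N$, and so $N\circ\sigma^{12}=N$. ∎

Put $\delta=v(u)$, where $u$ is now a scalar such that $u\omega$ is a Néron differential of $E$ over a finite extension of $\mathbb Q_p$ where $E$ is semistable. The following estimate is well known, and we include a proof.

**Lemma 2.2.** *If $E$ is potentially supersingular, then $N(a)-\delta\ge\eta(E)$ for all $a\in T_W$.*

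*Proof.* Let $\hat E$ be the formal group of a good model over $\mathcal O_{\mathbb C_p}$. Let $w$ be the least valuation of a nonzero point of $\hat E[p]$. The Newton polygon of $[p](X)$ gives $pw=\eta(E)$; see [Kz, §3.10].

We have $[p](X)=\text{unit}\cdot\prod_{x\in\hat E[p]}(X-x)$. Hence $v([p]x)=p^2v(x)$ whenever $v(x)<w$. By induction, points of order $p^k$ have valuation at least $w/p^{2k-2}$.

It suffices to treat $a=(a_k)\in T\smallsetminus pT$. By Cartier duality, $a$ defines a homomorphism $f:\hat E\to\hat{\mathbb G}_m$. The Hodge–Tate image of $a$ is the pullback of $dX/(1+X)$, so $N(a)-\delta=v(f'(0))$.

The Weil pairing is alternating, so $f\in\mathcal O_{\mathbb C_p}[[X]]$ vanishes at all multiples of all the $a_k$. For each $k\geq 1$, exactly $D_k$ of these points have order $p^k$. Dividing $f$ by the corresponding linear factors gives
$$v(f'(0))\ge\sum_{k\ge1}D_k\,w/p^{2k-2}=pw.\qquad∎$$

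## 3. Dual exponentials in the cyclotomic tower

Let $K_n$ be the completion of $\mathbb Q_n$ at $p$, with ring of integers $O_n$ and normalised valuation $v_n=p^nv$. Let $\operatorname{Tr}$ be the trace from $K_n$ to $K_{n-1}$. For a subgroup $A\subset K_n$ put $A^0=A\cap\ker\operatorname{Tr}$. The space $K_n^0$ has dimension one over $R_n[1/p]$.

Let $\Sigma\subset\mathbb Z$ be the set of $m\not\equiv1\pmod p$ if $p$ is odd, and the set of odd $m$ if $p=2$. Define $\kappa:\mathbb Z\to\mathbb Z$ by $\kappa(0)=0$ and $\kappa(m+1)-\kappa(m)=\mathbf 1_\Sigma(m)$. Then $\kappa(m)-(1-1/p)m$ depends only on $m$ modulo $p$.

**Lemma 3.1.** *Let $n\ge1$ and $\zeta=\zeta_{p^s}$.*

(a) *We have $O_n=O_{n-1}\oplus O_n^0$, and $O_n^0$ is generated over $R_n$ by $\operatorname{Tr}_{\mathbb Q_p(\zeta)/K_n}\zeta$.*

(b) *For nonzero $x\in K_n^0$, we have $v_n(x)\in\Sigma$ and $[O_n^0:R_nx]=\kappa(v_n(x))$.*

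*Proof.* (a) The ring $\mathbb Z_p[\zeta]$ is the direct sum of $\mathbb Z_p[\zeta^p]$ and the span of the primitive $p^s$th roots of unity. The latter have trace zero to $\mathbb Q_p(\zeta^p)$. For odd $p$, take invariants under $\operatorname{Gal}(\mathbb Q_p(\zeta)/K_n)$, which has order prime to $p$. For $p=2$, use the basis of $O_n$ formed by $1$ and the $\zeta^j+\zeta^{-j}$ with $0<j<2^n$.

(b) We first show that the set of valuations attained on $K_n^0$ is $\Sigma$. For $p=2$ we have $K_n^0=(\zeta+\zeta^{-1})K_{n-1}$, and $\zeta+\zeta^{-1}$ is a uniformiser.

For odd $p$, the trace-zero subspace of $\mathbb Q_p(\zeta)/\mathbb Q_p(\zeta^p)$ has basis $\zeta(\zeta-1)^j$ with $0\le j\le p-2$. So $(p-1)v_n(x)\not\equiv-1\pmod p$, that is, $v_n(x)\in\Sigma$. Since $K_n^0$ has dimension $p-1$ over $K_{n-1}$ and the extension is totally ramified, all $p-1$ permitted classes occur.

The sets $\mathrm{Fil}^m=\{x\in K_n^0:v_n(x)\ge m\}$ are $R_n$-lattices, and $\mathrm{Fil}^m/\mathrm{Fil}^{m+1}$ has length $\mathbf 1_\Sigma(m)$. The $R_n$-lattices in $K_n^0$ are totally ordered by inclusion. Hence $R_nx=\mathrm{Fil}^{v_n(x)}$, which proves (b). ∎

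### Overconvergent vectors

Let $\mathbb C_p^\flat$ be the tilt of $\mathbb C_p$, with valuation $v(x)=v(x^\sharp)$. Let $\tilde A^\dagger\subset W(\mathbb C_p^\flat)$ be the ring of overconvergent Witt vectors. It consists of the $x=\sum_{k\ge0}p^k[x_k]$ such that, for some $c$, we have $v(x_k)\ge-c(k+1)$ for all $k$.

This ring contains $W$ and is stable under the Frobenius $\varphi$. It satisfies $\tilde A^\dagger[1/p]\cap W(\mathbb C_p^\flat)=\tilde A^\dagger$.

For $x\in\tilde A^\dagger$ and large $s$, the series $\varphi^{-s}(x)$ converges in $B_{\rm dR}^+$. Its image in $\mathbb C_p$ is
$$\operatorname{ev}_s(x)=\sum_kp^k\big(x_k^{1/p^s}\big)^\sharp .$$
Where defined, $\operatorname{ev}_s$ respects sums and products. It equals $\sigma^{-s}$ on $W$, and $\operatorname{ev}_s\circ\varphi=\operatorname{ev}_{s-1}$. The growth condition gives
$$v\big(\operatorname{ev}_s(x)-(x_0^{1/p^s})^\sharp\big)\ge\tfrac12\qquad\text{for large }s.\tag{4}$$
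In particular, if $x_0\ne0$, then $v(\operatorname{ev}_sx)=v(x_0)/p^s$ for large $s$.

**Lemma 3.2.** *Let $y\in\tilde A^\dagger\otimes T$, and suppose that $h(\operatorname{ev}_sy)\ne0$ for large $s$. Then*
$$v(h(\operatorname{ev}_sy))=A_s+B_s/p^s$$
*for large $s$, where $A_s\in N(T_W)$ and $B_s$ are rational and $r$-periodic.*

*Proof.* Let $U$ be the $W[1/p]$-span of the two coordinates of $y$. The module $U^+=U\cap W(\mathbb C_p^\flat)$ is the unit ball of a norm on $U$, so it is free over $W$ of rank $1$ or $2$. It lies in $\tilde A^\dagger$, and $U^+/p$ embeds in $\mathbb C_p^\flat$.

We can choose a basis $(u_i)$ of $U^+$ whose reductions have distinct valuations $b_i$. Indeed, the residue field of $\mathbb C_p^\flat$ is $\overline{\mathbb F}_p$. So if the two valuations agree, subtracting a suitable $W$-multiple of one basis vector from the other raises its valuation.

Write $y=\sum_iu_ia_i$ with $a_i\in T_W$. Then
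$$h(\operatorname{ev}_sy)=\sum_i\operatorname{ev}_s(u_i)\,h(\sigma^{-s}a_i),$$
and the $i$th term has valuation $N(\sigma^{-s}a_i)+b_i/p^s$.

By Lemma 2.1, $N(\sigma^{-s}a_i)$ is constant when $s$ runs through a class modulo $r$. The $b_i$ are distinct. So for all large $s$ in that class, one fixed term has strictly smallest valuation. ∎

### The reciprocity law

Let $H=\operatorname{Gal}(\overline{\mathbb Q}_p/\mathbb Q_p(\mu_{p^\infty}))$. We use the following theorem of Fontaine and Cherbonnier–Colmez, valid for a lattice $T$ in any de Rham representation $V$ [CC, Thm II.1.3, Prop. III.3.2, Thm IV.2.1]. See also [Be].

> Let $(c_s)\in\varprojlim H^1(\mathbb Q_p(\mu_{p^s}),T)$. There is $y_0\in(\tilde A^\dagger\otimes T)^H$ such that, for large $s$, the element $p^{-s}\varphi^{-s}(y_0)\in B^+_{\rm dR}\otimes V$ lies in $\mathbb Q_p(\mu_{p^s})((t))\otimes D_{\rm dR}(V)$ and has constant term $\exp^*(c_s)$.

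Let $z=(z_n)\in\varprojlim H^1(K_n,T)$, and write $\exp^*(z_n)=x_n\omega$ with $x_n\in K_n$. Then $\operatorname{Tr}x_n=x_{n-1}$, so
$$x_n^0=x_n^0(z):=x_n-x_{n-1}/p$$
is the projection of $x_n$ to $K_n^0$. When it is nonzero, put
$$k_n(z)=[O_n^0:R_n\,p^sx_n^0]=\kappa\big(v_n(p^sx_n^0)\big).$$

**Proposition 3.3.** *Suppose that $x_n^0\neq0$ for large $n$. Then $k_n(z)=A_nD_n+B_n$, where $A_n\in N(T_W)$ and $B_n$ are rational and $r$-periodic.*

*Proof.* The restrictions of the $z_n$ to $\mathbb Q_p(\mu_{p^s})$ are compatible under corestriction, and $\exp^*$ commutes with restriction. Let $y_0$ be the vector given by the reciprocity law.

By (2), the constant term of $\varphi^{-s}(y_0)$ is $h(\operatorname{ev}_sy_0)\,\omega$. Hence $p^sx_n=h(\operatorname{ev}_sy_0)$. Subtracting the same identity for $n-1$ gives
$$p^sx_n^0=h(\operatorname{ev}_sy),\qquad y=(1-\varphi)y_0\in(\tilde A^\dagger\otimes T)^H.\tag{5}$$

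By Lemma 3.2, the integer $m_n=v_n(p^sx_n^0)$ equals $A_np^n+B_n'$, with $A_n\in N(T_W)$ and $B'_n$ both $r$-periodic. Then $m_{n+2r}-m_{n+r}=p^r(m_{n+r}-m_n)$, so $m_n$ modulo $p$ is eventually $r$-periodic. Since $k_n(z)=\kappa(m_n)$, the claim follows. ∎

## 4. Volumes of local points

In this section only, $K/\mathbb Q_p$ is any finite extension and $K_\infty=\bigcup K_n$ is any totally ramified $\mathbb Z_p$-extension of $K$. Let $E/K$ be an elliptic curve with invariant differential $\omega$, and define $\delta$ as in §2.

The differential gives a logarithm $\log:E(K_n)\to K_n$. For an open subgroup $U\subset E(K_n)$ put
$$\operatorname{vol}(U)=\int_U|\omega|=|U_{\rm tors}|\cdot\operatorname{meas}(\log U),$$
where the ring of integers of $K_n$ has measure $1$.

**Proposition 4.1.** *Assume that $K=\mathbb Q_p$ or that $E$ is potentially supersingular. Then*
$$\operatorname{ord}_p\operatorname{vol}(E(K_n))=\delta\,[K_n:\mathbb Q_p]+\lambda_0n+c_n,$$
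*where $c_n$ is eventually $2$-periodic and $\lambda_0\in\{0,1\}$. If $E$ has potentially good reduction, then $\lambda_0=0$.*

*Proof.* **Step 0: set-up.** Choose a finite Galois extension $L/K$ over which $E$ has good or split multiplicative reduction. Let $k$ be its residue field, and let $\mathcal G/\mathcal O_L$ be the identity component of the Néron model.

After an unramified enlargement of $L$, we have $k\supset\mathbb F_{p^2}$ and $\mathcal G_k\cong C_k$, where $C/\mathbb F_{p^2}$ is one of the following:

- the group $\mathbb G_m$;
- an ordinary elliptic curve defined over $\mathbb F_p$;
- a supersingular elliptic curve whose $p^2$-Frobenius is $-p$ (every supersingular curve has such a model).

In each case, all geometric isomorphisms between $C$ and its conjugates over $\mathbb F_p$ are defined over $\mathbb F_{p^2}$.

Replacing $L$ by some $LK_m$, we may assume that $LK_\infty/L$ is totally ramified. Put $L_n=LK_n$, with maximal ideal $\mathfrak m$. For large $n$, the group $G=\operatorname{Gal}(L_n/K_n)$ is independent of $n$. Tate's estimates for the different [Ta, §3, Props 5 and 9] give
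$$v(\mathfrak D_{L_{n+1}/L_n})\to1,\qquad v(\mathfrak D_{L_n/K_n})=O(p^{-n}).\tag{6}$$
So there is $d\ge1$, independent of $n$, such that $\mathfrak m^{-d}$ contains an element $\alpha$ with $\sum_{g\in G}g\alpha=1$.

For $a\ge0$ put
$$U^a=\ker\big(\mathcal G(\mathcal O_{L_n})\to\mathcal G(\mathcal O_{L_n}/\mathfrak m^a)\big),\qquad Y^a=\mathfrak m^a\otimes\operatorname{Lie}\mathcal G .$$
These are $G$-modules. For $a\ge1$ there are canonical $G$-isomorphisms $U^a/U^{2a}\cong Y^a/Y^{2a}$, compatible with the filtrations.

**Step 1: lifting invariants.** We claim that if $b>2d$ and $x\in U^0$ is $G$-invariant modulo $U^b$, then $x$ is congruent modulo $U^{b-d}$ to an element of $(U^0)^G$.

Choose $c_g\in Y^b$ representing $gx-x$ in $U^b/U^{2b}$, and put $w=\sum_gg(\alpha)c_g\in Y^{b-d}$. The cocycle relation gives $gw-w\equiv-c_g\pmod{Y^{2b-d}}$.

Let $w'\in U^{b-d}$ correspond to $w$ modulo $U^{2b-2d}$. Then $x+w'$ is invariant modulo $U^{2b-2d}$. Since $2b-2d>b$, iterating proves the claim. The same argument applies to $Y^\bullet$.

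Consequently, for $a>d$, the groups $(U^0)^G$ and $(U^0/U^{a+d})^G$ have the same image in $U^0/U^a$. The same holds for $Y^\bullet$.

**Step 2: reduction to a finite ring.** Let $a\ge d+1$. By Step 1, $(U^a)^G/(U^{a+1})^G$ is the image of $(U^a/U^{a+1+d})^G$ in $U^a/U^{a+1}$. Since $a+1+d\le2a$, it is isomorphic to $(Y^a)^G/(Y^{a+1})^G$.

For very large $a$, the logarithm is a $G$-isomorphism $U^a\to Y^a$. Descending induction on $a$ therefore gives $\operatorname{vol}((U^{d+1})^G)=\operatorname{meas}((Y^{d+1})^G)$. Hence
$$\frac{\operatorname{vol}((U^0)^G)}{\operatorname{meas}((Y^0)^G)}=\frac{|(U^0)^G/(U^{d+1})^G|}{|(Y^0)^G/(Y^{d+1})^G|}.\tag{7}$$

Put $\mathcal B_n=\mathcal O_{L_n}/\mathfrak m^{2d+1}$. By Step 1, the right side of (7) is determined by the filtered $G$-modules $\mathcal G(\mathcal B_n)$ and $\mathcal B_n\otimes\operatorname{Lie}\mathcal G$.

For large $n$, the map $\mathcal O_L\to\mathcal B_n$ factors through $k$. So these modules are $C(\mathcal B_n)$ and $\mathcal B_n\otimes\operatorname{Lie}C$. An element $g\in G$ acts on them through its action on $\mathcal B_n$, followed by an isomorphism $g^*C_k\to C_k$. This isomorphism is independent of $n$, and is defined over $\mathbb F_{p^2}$ by Step 0. Thus (7) depends only on the $\mathbb F_{p^2}$-algebra $\mathcal B_n$ with its $G$-action.

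**Step 3: periodicity.** By (6), for large $n$ we have $v(gx-x)\ge1/(2p)$ for all $x\in\mathcal O_{L_{n+1}}$ and $g\in\operatorname{Gal}(L_{n+1}/L_n)$. So the norm of $x$ is congruent to $x^p$ modulo elements of valuation at least $1/(2p)$.

For large $n$, the norm therefore induces a $G$-equivariant ring homomorphism $\mathcal O_{L_{n+1}}\to\mathcal B_n$. It takes uniformisers to uniformisers and is the $p$th power map on $k$. So it induces an isomorphism $\mathcal B_{n+1}\cong\mathcal B_n$. The composite $\mathcal B_{n+2}\cong\mathcal B_n$ is $\mathbb F_{p^2}$-linear. Hence (7) is $2$-periodic.

Next, $(Y^0)^G=\{x\in K_n:v(x)\ge-\delta\}$ has measure $p^{f\lfloor\delta ep^n\rfloor}$, where $e$ and $f$ are the ramification and residue degrees of $K/\mathbb Q_p$. We have $12\delta=v(\Delta(E,\omega))$ in the potentially good case, and $4\delta=v(c_4(E,\omega))$ otherwise. So $12\delta e\in\mathbb Z$. Since $p^{n+2}\equiv p^n\pmod{12}$ for $n\ge2$, the fractional part of $\delta ep^n$ is $2$-periodic. This proves the formula for $(U^0)^G$, with $\lambda_0=0$.

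**Step 4: components.** For potentially good reduction, $(U^0)^G=E(K_n)$ and we are done.

Otherwise $K=\mathbb Q_p$, and $E$ is the twist of a Tate curve with parameter $q$ by some $\mathbb Q_p(\sqrt D)$. If $\sqrt D\in K_\infty$, the index of $(U^0)^G$ in $E(K_n)$ is $p^nv(q)$, which gives $\lambda_0=1$.

If $\sqrt D\notin K_\infty$, the index is $2$ or $1$ according as $q$ is or is not a norm from $K_n(\sqrt D)$ [Si, Cor. V.5.4]. The Hilbert symbol $(q,D)_{K_n}=(q,D)_{\mathbb Q_p}^{p^n}$ is constant for $n\ge1$, so the index is constant. ∎

## 5. Proof of Theorem A

We return to the notation of §3.

### 5.1. Global input

Let $S$ consist of $p$, $\infty$ and the primes of bad reduction. Let $H^i_n$ be the cohomology of $T$ for the maximal extension of $\mathbb Q_n$ unramified outside $S$, and put $\mathbf H^i=\varprojlim H_n^i$. We use the following results, which hold for all $E$ and all $p$.

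- **(K1)** The $\Lambda$-module $\mathbf H^2$ is finitely generated and torsion, and $\mathbf H^1[1/p]$ is free of rank one over $\Lambda[1/p]$ [Ka, Thm 12.4].
- **(K2)** There are a class $z^{\rm K}\in\mathbf H^1$ and $c\in\mathbb Q^\times$ such that $\sum_g\chi(g)\,g(x_n(z^{\rm K}))=c\,L(E,\chi,1)/\Omega_E$ for all nontrivial characters $\chi$ of $\operatorname{Gal}(\mathbb Q_n/\mathbb Q)$ [Ka, Thm 12.5].
- **(K3)** Only finitely many of these $L$-values vanish ([Ro]; see [Ka, Thm 13.5]).
- **(K4)** The group $E(\mathbb Q_\infty)_{\rm tors}$ is finite [Ri].

The module $\mathbf H^1$ has no $p$-torsion, because $\varprojlim E(\mathbb Q_n)[p]=0$. Fix $z\in\mathbf H^1$ generating $\mathbf H^1[1/p]$, and write $x_n=x_n(z)$. By (K2) and (K3), $x_n^0\ne0$ for large $n$.

The module $Z=\mathbf H^1/\Lambda z$ is killed by a power of $p$. Let $p^m$ be the least such power. There are then $z'\in\mathbf H^1$ and $f\in\Lambda\smallsetminus p\Lambda$ with $p^mz'=fz$. Localising at $p\Lambda$ shows that $\mu(Z)=m$. Since $\operatorname{len}(R_n/f)$ is eventually constant,
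$$k_n(z)=k_n(z')+mD_n+\text{const}.\tag{8}$$

### 5.2. An Euler characteristic

For an inverse system $(M_n)$ whose transition maps have finite kernel and cokernel, put
$$\operatorname{ind}M_n=\operatorname{len}\ker(M_n\to M_{n-1})-\operatorname{len}\operatorname{coker}(M_n\to M_{n-1}).$$
This is additive in exact sequences. It is a variant of Kobayashi's rank [Ko, §10].

Let $S_n$ be the compact Selmer group over $\mathbb Q_n$, and let $X_n$ be the Pontryagin dual of $\mathrm{Sel}_{p^\infty}(E/\mathbb Q_n)$. Let $P_n$ be the quotient of $H^1(K_n,T)$ by the Kummer image of the $p$-adic completion of $E(K_n)$.

By local duality and [BK, §3], $\exp^*$ identifies $P_n$ with the lattice in $K_n$ dual to $\log E(K_n)$ under the trace form. Corestriction becomes $\operatorname{Tr}$.

At places not above $p$, including the real places, the Kummer image is all of $H^1(\cdot,T)$. So the Cassels–Poitou–Tate sequence reads
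$$0\to S_n\to H_n^1\to P_n\to X_n\to H^2_n\to\mathcal L_n\to E(\mathbb Q_n)[p^\infty]^\vee\to0,$$
where $\mathcal L_n=\bigoplus_{w\mid S}H^2(\mathbb Q_{n,w},T)$. It is compatible with corestriction.

Descent gives exact sequences
$$0\to\mathbf H^i/\omega_n\to H^i_n\to\mathbf H^{i+1}[\omega_n]\to0,$$
in which the transition map on the last term is multiplication by $\Phi_n$. The module $\mathbf H^3=H^3(\mathbb R,T)\otimes\Lambda$ has no $\omega_n$-torsion, so $H_n^2=\mathbf H^2/\omega_n$.

The kernel of the map $\Lambda_n\to\mathbf H^1/\omega_n$, $1\mapsto z$, is a quotient of $Z[\omega_n]$. It is therefore zero, because $\Lambda_n$ has no $p$-torsion. Put $I_n=\ker(\Lambda_n\to P_n)$. We obtain exact sequences
$$0\to Z/\omega_n\to H_n^1/\Lambda_nz_n\to\mathbf H^2[\omega_n]\to0$$
and
$$0\to I_n\to S_n\to H^1_n/\Lambda_nz_n\to P_n/\Lambda_nx_n\to X_n\to\mathbf H^2/\omega_n\to\mathcal L_n\to E(\mathbb Q_n)[p^\infty]^\vee\to0 .$$
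We now compute the index of each term.

**(i) The terms $I_n$ and $P_n/\Lambda_nx_n$.** Map the exact sequence $0\to\omega_{n-1}\Lambda_n\to\Lambda_n\to\Lambda_{n-1}\to0$ to the exact sequence $0\to P_n^0\to P_n\to\operatorname{Tr}P_n\to0$ by $1\mapsto x_n$. Since $x_n^0\ne0$, the left vertical map is injective with finite cokernel. The snake lemma shows that both indices are defined, and that
$$J_n:=\operatorname{ind}(P_n/\Lambda_nx_n)-\operatorname{ind}I_n=[P_n^0:\omega_{n-1}R_nx_n^0]-[P_{n-1}:\operatorname{Tr}P_n].$$

**(ii) The Selmer terms.** By (i) and (K1), the rank of $X_n$ is bounded. Together with (K4), this implies that restriction is eventually an isomorphism on the divisible parts of the Selmer groups [DD, Thm 7.4]. The torsion subgroup of $X_n$ is dual to $Ш^\circ[p^\infty]$. Hence $\operatorname{ind}X_n=e_n-e_{n-1}$.

The group $S_n$ is an extension of $T_p\mathrm{Sel}_{p^\infty}(E/\mathbb Q_n)$ by $E(\mathbb Q_n)[p^\infty]$. So restriction $S_{n-1}\to S_n$ is also an isomorphism. Since $\mathrm{cor}\circ\mathrm{res}=p$, the index $\operatorname{ind}S_n=-\operatorname{rank}S_n$ is constant. The term $E(\mathbb Q_n)[p^\infty]^\vee$ has index $0$.

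**(iii) The Iwasawa modules.** For a finitely generated torsion $\Lambda$-module $M$, there is an exact sequence
$$0\to M[\Phi_n]\to M[\omega_n]\xrightarrow{\Phi_n}M[\omega_{n-1}]\to M/\Phi_n\to M/\omega_n\to M/\omega_{n-1}\to0 .$$
With the structure theorem, it gives
$$\operatorname{ind}(M/\omega_n)-\operatorname{ind}M[\omega_n]=\operatorname{len}M/\Phi_n-\operatorname{len}M[\Phi_n]=\mu(M)D_n+\lambda(M).$$
We apply this to $M=\mathbf H^2$.

If all the $M/\omega_n$ are finite, Iwasawa's formula gives $\operatorname{ind}(M/\omega_n)=\mu(M)D_n+\lambda(M)$. This applies to $Z$. It also applies to $\mathcal L=\varprojlim\mathcal L_n$, since $\mathcal L/\omega_n=\mathcal L_n$ is finite.

By (K4), the map $\mathbf H^2\to\mathcal L$ has finite cokernel. So $a=\mu(\mathbf H^2)-\mu(\mathcal L)$ is a non-negative integer.

Taking the alternating sum of the indices gives
$$e_n-e_{n-1}=J_n+(a-m)D_n+\text{const}.\tag{9}$$

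### 5.3. The local term

Put $\varrho_n=[P_n:O_n]$. By Lemma 3.1(a), $\operatorname{Tr}O_n=pO_{n-1}$. Hence
$$\varrho_n=[P_n^0:O_n^0]+[\operatorname{Tr}P_n:pO_{n-1}]=[P_n^0:O_n^0]-[P_{n-1}:\operatorname{Tr}P_n]+\varrho_{n-1}+p^{n-1}.$$
Since $\operatorname{len}(R_n/\omega_{n-1})=p^{n-1}$, we also have
$$[P_n^0:\omega_{n-1}R_nx_n^0]=[P_n^0:O_n^0]+k_n(z)-sD_n+p^{n-1}.$$
Therefore
$$J_n=\varrho_n-\varrho_{n-1}+k_n(z)-sD_n.\tag{10}$$

As $P_n$ is the dual lattice of $\log E(K_n)$,
$$\varrho_n=v(\operatorname{disc}K_n)+[O_n:\log E(K_n)]=v(\operatorname{disc}K_n)+\operatorname{len}E(K_n)[p^\infty]-\operatorname{ord}_p\operatorname{vol}(E(K_n)).$$
We compute how each of these three terms changes from $n-1$ to $n$.

- By the conductor–discriminant formula, $v(\operatorname{disc}K_n)$ increases by $sD_n$.
- The finite group $E(K_n)[p^\infty]$ is dual to $M/\omega_n$, where $M=E(K_\infty)[p^\infty]^\vee$ is finitely generated over $\mathbb Z_p$. So its length increases by a constant.
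- By Proposition 4.1, $\operatorname{ord}_p\operatorname{vol}(E(K_n))$ increases by $\delta D_n$ plus a $2$-periodic sequence.

Substituting into (10), and using (8) and (9), we obtain
$$e_n-e_{n-1}=k_n(z')+(a-\delta)D_n+(\text{a }2\text{-periodic sequence}).\tag{11}$$
Proposition 3.3, applied to $z'$, now gives $r$-periodic rational sequences $\alpha_n,\beta_n$ with
$$\boxed{\,e_n-e_{n-1}=\alpha_nD_n+\beta_n,\qquad\alpha_n\in a+N(T_W)-\delta.\,}\tag{12}$$

### 5.4. Parts 1 and 2

Extend $\alpha_n$ periodically to all $n\in\mathbb Z$, and put
$$\mu_n=(1-1/p)\sum_{j\ge0}\alpha_{n-j}\,p^{-j}.$$
This sequence is rational and $r$-periodic, and $\mu_np^n-\mu_{n-1}p^{n-1}=\alpha_nD_n$. Let $\lambda$ be the mean of the $\beta_n$ over a period. By (12), $e_n-\mu_np^n-\lambda n$ is eventually $r$-periodic. This proves part 1.

In the potentially supersingular case, Lemma 2.2 and $a\ge0$ give $\alpha_n\ge\eta(E)$. Each $\mu_n$ is a weighted average of the $\alpha_j$, which proves part 2.

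### 5.5. Part 3

Let $p=2$, with $\mathbb Q_2(E[2])$ unramified of degree $3$. This holds for $y^2=x^3+x+1$, because the cubic is irreducible modulo $2$.

Choose a Frobenius lift $g\in H$. It acts on $\overline{\mathbb F}_2\otimes E[2]$ as $\bar\rho(g)\sigma$, where $\bar\rho(g)$ has order $3$. By Lang's theorem, its fixed vectors form an $\mathbb F_2$-structure on this plane. The $g$-stable lines are the three lines spanned by nonzero fixed vectors. On the fixed vectors $\sigma$ acts as $\bar\rho(g)^{-1}$, so $\sigma$ permutes these three lines cyclically.

Let $N_0=\min N(T)$. The elements of $T_W$ with $N>N_0$ reduce modulo $2$ to a line $\ell_0$, which is $g$-stable.

Let $y$ be the vector of (5) attached to $z'$. Write $y=2^jy_1$ with $y_1\not\equiv0\pmod 2$. Write the reduction of $y_1$ as $cw$, where $c\in\mathbb C_2^\flat$, and $w\in\mathcal O_{\mathbb C_2^\flat}\otimes E[2]$ has nonzero image $\bar w$ in $\overline{\mathbb F}_2\otimes E[2]$. Since $y$ is $H$-invariant, $\bar w$ spans a $g$-stable line.

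By (4), $\operatorname{ev}_s(y_1)$ is $(c^{1/2^s})^\sharp$ times an element of $\mathcal O_{\mathbb C_2}\otimes T$ that reduces to $\sigma^{-s}\bar w$. Hence
$$v_n(2^sx_n^0(z'))=2^n(j+N_0)+v(c)/4+\varepsilon_n,$$
where $\varepsilon_n\ge0$, and $\varepsilon_n>0$ exactly when $\sigma^{-s}\bar w\in\ell_0$. This happens for exactly one class of $n$ modulo $3$.

For odd $m$ we have $\kappa(m)=(m-1)/2$. So by (11), $e_n-e_{n-1}-\varepsilon_n/2$ is $2$-regular.

Suppose a formula as in part 1 held with a period $r'$ prime to $3$. Then $\varepsilon_n$ would be $2r'$-regular. It vanishes infinitely often in each class modulo $2r'$, so it would vanish for all large $n$. This is a contradiction, and the proof of Theorem A is complete. ∎

## 6. Proofs of Theorems B and C

**Proof of Theorem B.** By the isogeny invariance of the Birch–Swinnerton-Dyer formula, in the form [DD, Thm 8.2], the left side equals
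$$2\operatorname{ord}_p\frac{|E(F_n)[p^\infty]|}{|E'(F_n)[p^\infty]|}+l^n\operatorname{ord}_p\frac{\Omega_{E'/F}}{\Omega_{E/F}}+\sum_{\mathfrak p}g_{\mathfrak p,n}\operatorname{ord}_p\gamma_{\mathfrak p,n}.$$
Here $\mathfrak p$ runs over the bad primes, and $g_{\mathfrak p,n}$ is the number of primes $w$ of $F_n$ above $\mathfrak p$. In terms of Tamagawa numbers and minimal differentials at $\mathfrak p$ and $w$,
$$\gamma_{\mathfrak p,n}=\frac{c_w(E')}{c_w(E)}\left|\frac{\omega'_{\mathfrak p}/\omega'_w}{\omega_{\mathfrak p}/\omega_w}\right|_w .$$

The torsion term is eventually constant. For $l\ne p$, the group $\mathbb Z_l$ acts on $E(F_\infty)[p^\infty]$ through a finite quotient, so the torsion groups stabilise. For $l=p$, both lengths are eventually linear in $n$, as in §5.3, and their difference is bounded because of the isogeny.

A totally split prime $\mathfrak p$ contributes a constant multiple of $l^n$. For every other $\mathfrak p$, the number $g_{\mathfrak p,n}$ stabilises. If $\mathfrak p$ is unramified, $\gamma_{\mathfrak p,n}$ is a ratio of Tamagawa numbers and also stabilises. By [DD, Prop. 8.5(1)], $\operatorname{ord}_p\gamma_{\mathfrak p,n}$ stabilises for ramified $\mathfrak p$ too, unless $\mathfrak p\mid p$ and $E$ is additive potentially supersingular at $\mathfrak p$.

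In this remaining case $l=p$. With $k_w$ the residue field, we have
$$\int_{E(F_{n,w})}|\omega_{\mathfrak p}|=c_w(E)\,|\omega_{\mathfrak p}/\omega_w|_w\,\frac{|\tilde E_{\rm ns}(k_w)|}{|k_w|}.$$
The last factor is an isogeny invariant. So $\gamma_{\mathfrak p,n}$ is the ratio of the volumes of $E'(F_{n,w})$ and $E(F_{n,w})$.

Apply Proposition 4.1 over a layer beyond which $\mathfrak p$ is totally ramified. It shows that $\operatorname{ord}_p\gamma_{\mathfrak p,n}$ is a constant multiple of $p^n$ plus a $2$-periodic sequence.

Summing gives the asserted form, and comparison with [DD, Thm 1.2] identifies $\mu$. In cyclotomic towers over $\mathbb Q$ the divisible Selmer factors stabilise [DD, Cor. 7.6], which gives the last assertion. ∎

**Proof of Theorem C.** Consider the map $x\mapsto\sum_g\chi(g)g(x)$ on $K_n$. It kills $K_{n-1}$, and on $K_n^0$ it is semilinear for the embedding $\bar\chi:R_n\to\mathbb C_p$. It takes the generator of $O_n^0$ in Lemma 3.1(a) to $\tau(\chi)$.

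Since $\tau(\chi)\tau(\bar\chi)=p^s$, (K2) gives
$$v\big(c\,\tau(\bar\chi)L(E,\chi,1)/\Omega_E\big)=k_n(z^{\rm K})/D_n .$$
The first assertion now follows from Proposition 3.3.

The Mazur–Tate element $\theta_n\in\Lambda_n[1/p]$ satisfies $\bar\chi(\theta_n)=\tau(\bar\chi)L(E,\chi,1)/\Omega_E$, up to a fixed normalising constant. At an additive prime, the norm relations of [MT] show that $\theta_n$ maps to zero in $\Lambda_{n-1}[1/p]$.

So, as a polynomial in $\gamma-1$ of degree less than $p^n$, we have $\theta_n=\omega_{n-1}f_n$ with $\deg f_n<D_n$. It follows that $\mu(\theta_n)=\mu(f_n)$ and $\lambda(\theta_n)=p^{n-1}+\lambda(f_n)$. Moreover
$$v(\bar\chi(\theta_n))-\frac1{p-1}=\mu(f_n)+\frac{\lambda(f_n)}{D_n},\qquad0\le\lambda(f_n)<D_n .$$

Thus $\mu(\theta_n)$ is the integer part of the left side, which is eventually $r$-periodic by the first assertion. The same identity then shows that $\lambda(\theta_n)$ is $r$-regular. ∎
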